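\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
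\newcommand{\nin}[1]{\|#1\|_{\nu^{-1}}}
\newcommand{\nls}[1]{\|#1\|_{L^2+L^6}}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1}.}
\title[Reversal of the Magnus force]{Reversal of the Magnus Force on a Sphere Spinning in a Kinetic Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For a sphere spinning in a slow uniform stream of a hard sphere gas, we construct the steady Boltzmann solution and determine the leading term of the lift, uniformly over all Knudsen numbers. The lift coefficient is continuous. It tends to the Rubinow--Keller value in the continuum limit, and to $-\frac23$ times that value in the free molecular limit. Hence the Magnus force reverses its direction, and it vanishes exactly at an intermediate Knudsen number. The proof combines a reciprocity identity with $L^2+L^6$ and $L^4$ estimates whose constants do not depend on the size of the sphere.
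\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a rigid sphere of radius $R$ spin with angular velocity $\varpi$ in a fluid of unit density, which moves at infinity with velocity $U$. Besides the drag, the sphere feels a force orthogonal to $U$, the Magnus force. For the incompressible Navier--Stokes equations at small Reynolds number, Rubinow and Keller \cite{RK} computed it by matched asymptotic expansions and found $\pi R^3\,U\times\varpi$.

In a gas without collisions, with diffuse reflection at the wall, an explicit computation gives $-\frac23\pi R^3\,U\times\varpi$ instead \cite{Wa,IY,BSE}. This is the \emph{inverse Magnus effect}. One therefore expects the Boltzmann equation to have a critical Knudsen number at which the lift disappears. Volkov \cite{Vo} observed the change of sign in Monte Carlo simulations. Taguchi and Tsuji \cite{TT1,TT2} obtained, by a formal expansion in the Mach number, a formula for the lift at finite Knudsen number, and located its zero numerically for the BGK model.

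The rigorous theory of steady exterior Boltzmann flows has been concerned with existence, stability and the fluid limit. Ukai and Asano \cite{UA} and Maslova \cite{Ma} worked at a fixed Knudsen number. Esposito, Guo and Marra \cite{EGM} treated small Knudsen numbers, with a wall at rest and $U\ne0$. Dong, Ni and Zhang \cite{DNZ} recently treated small Knudsen numbers, with a tangentially moving wall and $U=0$. The lift is a second order effect which needs both motions, and these results do not determine it. To our knowledge, neither of the two limiting laws has been derived from the Boltzmann equation, and the reversal has not been proved.

In this paper we prove all three statements for hard spheres, with an error bound which is uniform from the free molecular to the continuum regime.

\medskip
We now formulate the problem. The unit of length is a fixed multiple of the mean free path, so that the Knudsen number is proportional to $1/R$, and $R\in(0,\infty)$ is arbitrary. Let
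\[
\Omega=\{x\in\R^3:|x|>R\},\qquad S=\partial\Omega,\qquad n=x/|x|,\qquad \gamma=S\times\R^3,\qquad \gamma_\pm=\gamma\cap\{\pm v\cdot n>0\},
\]
and $\mathrm d\gamma=|v\cdot n|\dd S\dd v$. Thus $\gamma_+$ describes the molecules emitted by the sphere. The symmetrized collision operator is
\[
Q(F,G)=\frac12\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,[F'G'_*+G'F'_*-FG_*-GF_*]\dd\omega\dd v_*,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Its gain part is denoted by $Q^+$. We put
\[
\mu_U(v)=(2\pi)^{-\frac32}\E^{-|v-U|^2/2},\qquad \mu=\mu_0,\qquad z(F)(x)=\sqrt{2\pi}\int_{v\cdot n<0}F\,|v\cdot n|\dd v .
\]
With $W=R\varpi$, the wall moves with velocity $V(x)=W\times n$. We study
\begin{equation}\label{main}
\begin{cases}
v\cdot\nabla F=Q(F,F)&\text{in }\Omega\times\R^3,\\
F=z(F)\,\mu_V&\text{on }\gamma_+,\\
F\to\mu_U&\text{as }|x|\to\infty .
\end{cases}
\end{equation}
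The force on the sphere is
\[
\cF(F)=-\int_S\int_{\R^3}v\,(v\cdot n)F\dd v\dd S .
\]

\medskip
\noindent{\bf Notation}. We set $M=\mu_U$, $\xi=v-U$, $\jv=(1+|v|^2)^{1/2}$ and
\[
\ell=1+R,\qquad \sigma=R\,\ell^{-\frac12},\qquad \delta=\ell\,|U| .
\]
Note that $\sigma\le R^{1/2}$, $R=\sigma\ell^{1/2}$ and $\sigma^2\delta=R^2|U|$. Let
\[
\cL_UG=-2Q(M,G),\qquad \cT_U=v\cdot\nabla+\cL_U,\qquad \cB G=G-z(G)\mu\ \text{ on }\gamma,\qquad j(r)=\int_{v\cdot n>0}r\,v\cdot n\dd v .
\]
The orthogonal projection in $L^2(M^{-1}\mathrm dv)$ on the null space of $\cL_U$ is
\[
\P G=M\big[\rho+u\cdot\xi+\tfrac12\theta(|\xi|^2-3)\big],\qquad G^\perp=G-\P G,\qquad p=\rho+\theta .
\]
We call $g$ \emph{microscopic} if $\int(1,v,|v|^2)g\dd v=0$, that is $\P g=0$. This property does not depend on $U$.

We write $\langle G,H\rangle_U=\iint GHM^{-1}\dd v\dd x$, and $\|G\|$ for the corresponding norm. Moreover $\|G\|_\nu=\|\jv^{1/2}G\|$, $\nin G=\|\jv^{-1/2}G\|$, and
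\[
a_G(x)=\Big(\int\jv G^2M^{-1}\dd v\Big)^{\frac12},\qquad \|G\|_w=\operatorname*{ess\,sup}\E^{3|v|^2/8}|G| .
\]
The norms $|G|_{\gamma_\pm}$ and $|G|_\gamma$ are those of $L^2(M^{-1}\mathrm d\gamma)$, and $|\cdot|_w$ is the boundary version of $\|\cdot\|_w$. For functions of $x$, $\|\cdot\|_q$ is the $L^q$ norm and $|\cdot|_2$ the $L^2(S)$ norm. Functions on $\Omega$ are extended by zero. We have $a_G\lesssim\|G\|_w$ and $|G|_\gamma\lesssim R|G|_w$.

Let $\cX$ be the class of $G$ with $\|G\|_w+\|G^\perp\|_\nu+\nls{a_G}<\infty$. We define
\begin{equation}\label{norm}
\tn G=\sigma^{-1}\big(\|G^\perp\|_\nu+\nls{a_G}\big)+R^{-1}|G|_\gamma+\ell^{-\frac12}\|G\|_w+|U|^{\frac14}R^{-\frac12}\|a_G\|_4,
\end{equation}
the last term being omitted when $U=0$. The condition at infinity in \eqref{main} is understood as $\tn{F-M}<\infty$. Finally, $O_t=\{|x|<t\}$ and $\chi_t(x)=\chi(|x|/t)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. \emph{No constant depends on $R$, $U$ or $W$.} Constants may depend on the number $\Lambda$ below.

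\medskip
We prove the following.

\begin{theorem}\label{thm}
There is a continuous function $h:(0,\infty)\to\R$ with the following properties. Fix $\Lambda\ge1$. There are $\delta_0,C_0>0$ such that, if $R>0$, $U\ne0$, $|W|\le\Lambda|U|$ and $\delta=(1+R)|U|\le\delta_0$, then:
\begin{itemize}
\item problem \eqref{main} has exactly one solution with $\tn{F-M}\le C_0|U|$, and $F\ge0$;
\item for every unit vector $e\perp U$,
\begin{equation}\label{lift}
\big|\cF(F)\cdot e-\pi R^2h(R)\,(U\times W)\cdot e\big|\lesssim\delta^{\frac12}R^2|U||W| .
\end{equation}
\end{itemize}
Moreover,
\begin{equation}\label{limits}
|h(R)+\tfrac23|\lesssim R^{\frac12}\quad\text{for }R\le1,\qquad\qquad |h(R)-1|\lesssim R^{-\frac12}\quad\text{for }R\ge1 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
There are absolute constants $0<R_-<R_+$, and $\delta_1=\delta_1(\Lambda)>0$, with the following property. Let $U\perp W$, $0<|W|\le\Lambda|U|$ and $(1+R_+)|U|\le\delta_1$. Then $\cF(F)\cdot(U\times W)$ is negative for $R\le R_-$, and positive for $R_+\le R\le\delta_1|U|^{-1}-1$. For some $R\in(R_-,R_+)$ the force $\cF(F)$ is exactly parallel to $U$.
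\end{corollary}

\begin{remark}
The Mach and Reynolds numbers are proportional to $|U|$ and $R|U|$. The hypothesis $\delta\le\delta_0$ says that both are small, and leaves the Knudsen number free. Varying $R$ with $U,W$ fixed amounts to varying the density of the gas around a given sphere.
\end{remark}

\begin{remark}
The coefficient $h$ is given by \eqref{defH}--\eqref{defh} in terms of two linearized flows. This is the formula found formally in \cite{TT1,TT2}, written in an invariant way. The computations there for the BGK model suggest that $h$ is monotone. We prove neither this nor the uniqueness of its zero.
\end{remark}

Sections \ref{sec:energy}--\ref{sec:L4} deal with the linear problem
\begin{equation}\label{lin}
\cT_UG=g\quad\text{in }\Omega\times\R^3,\qquad \cB G=r\quad\text{on }\gamma_+ .
\end{equation}
Its data are measured by
\[
\cN(g,r)=\nin g+|r|_{\gamma_+}+\ell^{\frac12}|j(r)|_2,\qquad \cD(g,r)=\sigma^{-1}\cN(g,r)+\ell^{-\frac12}\big(\|\jv^{-1}g\|_w+|r|_w\big).
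\]

\begin{theorem}\label{thmlin}
Let $R>0$ and let $\delta\ge0$ be smaller than an absolute constant. Assume that $\cD(g,r)<\infty$ and $a_{\P g}\in L^{6/5}$. Then \eqref{lin} has a unique solution in $\cX$, and
\begin{equation}\label{lin1}
\|G^\perp\|_\nu+\nls{a_G}+|\cB G|_{\gamma_-}+\ell^{-\frac12}|G|_\gamma\lesssim\cN(g,r)+\|a_{\P g}\|_{6/5}.
\end{equation}
If $g$ is microscopic, then also
\begin{equation}\label{lin2}
\|p\|_2\lesssim\cN(g,r),\qquad \tn G\lesssim\cD(g,r).
\end{equation}
\end{theorem}

We outline the argument. The energy inequality controls only $G^\perp$. To control $\P G$ we use the $L^2$--$L^6$--$L^\infty$ method of \cite{Guo,EGKM,EGM}, with the test functions in $v$ of those papers. As in \cite{EGM}, the scale invariance of the embedding $\dot H^1\subset L^6$ makes this possible in an exterior domain. We apply the method to the extension of $G$ by zero and ask for a bound in $L^2+L^6$. The estimate then holds for all $R$ at once (Section \ref{sec:L6}).

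The nonlinear term needs more decay. As in \cite{Ma,EGM}, and in the theory of the Oseen system \cite{Ga}, this comes from $U\neq0$. Here it takes the form of an $L^4$ bound, which follows from $L^2$ estimates of the balance laws (Section \ref{sec:L4}). The nonlinear solution is built in Section \ref{sec:nonlin}. Its positivity is obtained by the device of Arkeryd and Nouri \cite{AN}, in the form used in \cite{EGM}.

A direct expansion of $F$ in powers of $U$ fails at distances of order $1/|U|$ (Whitehead's paradox). We avoid it by subtracting the flow with $W=0$, which has no lift, and by computing the force through a reciprocity identity (Section \ref{sec:lift}). The use of such identities goes back to \cite{Ta,TT1}. The test function is the linearized flow of a translating sphere, with its Stokeslet tail removed beyond the distance $1/|U|$ (Section \ref{sec:rest}). The two limits of $h$ are computed in Section \ref{sec:limits}.

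\section{Energy estimate}\label{sec:energy}

The following facts are classical for $U=0$; see \cite[Ch.~7]{CIP} for (i), \cite[Lemma 3]{Guo} for (ii) and \cite{GPS} for (iii). For $|U|\le\frac12$ they follow by a translation in $v$. In (ii) the translation produces a factor $\E^{C|v-v'|}$, which is absorbed by decreasing $c$.

\begin{lemma}\label{coll}
\begin{enumerate}
\item[(i)] $\cL_U=\nu-K$ is self-adjoint in $L^2(M^{-1}\mathrm dv)$, $\nu\simeq\jv$, $K$ is bounded, and $\langle\cL_UG,G\rangle_U\gtrsim\|G^\perp\|_\nu^2$.
\item[(ii)] $M^{-1/2}KM^{1/2}$ has a symmetric kernel $\mathbf k$ with $|\mathbf k(v,v')|\lesssim|v-v'|^{-1}\E^{-c|v-v'|^2}$. With $w=\E^{3|v|^2/8}M^{1/2}$,
\[
\int|\mathbf k(v,v')|\,\E^{c|v-v'|^2}\Big(1+\frac{w(v)}{w(v')}\Big)\dd v'\lesssim\jv^{-1}.
\]
\item[(iii)] $Q(G,H)$ is microscopic, $\nin{Q(G,H)}\lesssim\|a_Ga_H\|_2$, and $\|\jv^{-1}Q(G,H)\|_w\lesssim\|G\|_w\|H\|_w$.
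\end{enumerate}
\end{lemma}

In this section and the next, $\delta$ is small, $\cD(g,r)<\infty$, and $G\in\cX$ solves the penalized problem
\begin{equation}\label{pen}
\lambda G+\cT_UG=g,\qquad \cB G=r\ \text{ on }\gamma_+,\qquad 0\le\lambda\le\lambda_0 .
\end{equation}
Here $\lambda_0$ is an absolute constant fixed in Subsection \ref{sub:lin}. If $\lambda>0$ we also assume $\|G\|_\nu<\infty$. Since $\|G\|_w$ and $\|\jv^{-1}v\cdot\nabla G\|_w$ are finite, $G$ has traces with $|G|_w\le\|G\|_w$, and Green's formula holds on bounded sets.

For any $H$ on $\gamma$, the function $\cB H$ has no mass flux through $\gamma_-$, and $\mu$ has no net flux. Hence
\begin{equation}\label{flux}
\int_{\R^3}(v\cdot n)H\dd v=j(\cB H).
\end{equation}
We abbreviate $z=z(G)$ and $j=j(r)$, and set
\[
D^2=\lambda\|G\|^2+\|G^\perp\|_\nu^2+|\cB G|_{\gamma_-}^2,\qquad E=D+\nin g+|r|_{\gamma_+}+|U||z|_2 .
\]
On $\gamma$ we put $G'=G-zM=\cB G+z(\mu-M)$. Then
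\begin{equation}\label{Gprime}
|G'-\cB G|_\gamma\lesssim|U||z|_2,\qquad |G'|_\gamma\lesssim E .
\end{equation}

\begin{proposition}\label{energy}
Let $\lambda>0$. Then
\begin{equation}\label{en}
D^2\lesssim|\langle g,G\rangle_U|+|r|_{\gamma_+}^2+|z|_2|j|_2+|U||z|_2^2 .
\end{equation}
The same holds for $\lambda=0$ and $g=0$, provided there are compactly supported cutoffs $0\le\phi_t\le1$, equal to $1$ near $S$ and tending to $1$, such that
\begin{equation}\label{noflux}
\iint(v\cdot\nabla\phi_t)\,G^2M^{-1}\dd v\dd x\to0 .
\end{equation}
\end{proposition}

\begin{proof}
For $\lambda>0$, \eqref{noflux} holds with $\phi_t=\chi_t$. By \eqref{flux}, $\int(v\cdot n)G'\dd v=j-z\,U\cdot n$. Therefore
\[
\int(v\cdot n)G^2M^{-1}\dd v=2zj-z^2\,U\cdot n+\int(v\cdot n)G'^2M^{-1}\dd v .
\]
Multiplying \eqref{pen} by $\phi_tG/M$ and letting $t\to\infty$, we get
\[
\lambda\|G\|^2+\langle\cL_UG,G\rangle_U+\tfrac12|G'|_{\gamma_-}^2=\langle g,G\rangle_U+\tfrac12|G'|^2_{\gamma_+}+\int_S\big(zj-\tfrac12z^2\,U\cdot n\big)\dd S .
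\]
We conclude by Lemma \ref{coll}(i) and \eqref{Gprime}.
\end{proof}

The next estimate uses the double Duhamel argument of \cite{Guo}.

\begin{proposition}\label{Linf}
$\|G\|_w\lesssim\nls{a_G}+\|\jv^{-1}g\|_w+|r|_w$.
\end{proposition}

\begin{proof}
Let $f=\E^{3|v|^2/8}G$, and let $K_w$ have the kernel $\mathbf k_w=\mathbf k\,w(v)/w(v')$. Let $t_b(x,v)\in[0,\infty]$ be the backward exit time from $\Omega$, and
\[
T\phi(x,v)=\int_0^{t_b}\E^{-(\lambda+\nu)s}\phi(x-sv,v)\dd s .
\]
Then $f=TK_wf+f_1+f_2$, with $|f_1|\lesssim d:=\|\jv^{-1}g\|_w+|r|_w$ and $|f_2|\lesssim\sup|z|$. The term $f_2$ is carried by the rays which leave the sphere. By convexity it vanishes on $\gamma_-$.

Let $\varkappa(v')$ be either $\mathbf k_w(v,v')$, or the kernel $\sqrt{2\pi}\,(v'\cdot n)_-\E^{-3|v'|^2/8}$ which gives $z$ in terms of $f$. By Lemma \ref{coll}(ii), for each $\varepsilon>0$ there is $N$, independent of $v$ and $n$, such that $\varkappa$ is within $\varepsilon$ in $L^1$ of a function bounded by $N$ and supported in $|v'|\le N$. We approximate in this way both $\varkappa$ and the inner kernel $\mathbf k_w$, and we discard the times $s\notin[\varepsilon,1/\varepsilon]$. This gives
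\[
\Big|\int\varkappa(v')\,TK_wf(x,v')\dd v'\Big|\le C\varepsilon\sup|f|+C_N\int_\varepsilon^{1/\varepsilon}\!\!\int_{|v'|\le N}a_G(x-sv')\dd v'\dd s\le C\varepsilon\sup|f|+C_\varepsilon\nls{a_G},
\]
after the change of variables $v'\mapsto x-sv'$. Call the right side $X$. The second choice of $\varkappa$ gives $\sup|z|\lesssim X+d$. The first then gives $|K_wf|\lesssim X+d$. Hence $\sup|f|\lesssim X+d$, and we take $\varepsilon$ small.
\end{proof}

\section{$L^2+L^6$ estimate of $\P G$}\label{sec:L6}

Integrating $\dv(n\phi^2)$ over $\Omega$, and using $\dv n\ge0$, we find $|\phi|_2^2\le2\int_\Omega|\phi||\nabla\phi|$. Applied to $\phi$, and with Hardy's inequality to $\chi_R\phi$, this yields
\begin{equation}\label{trace}
|\phi|_2\lesssim\|\phi\|_{H^1(\R^3)},\qquad |\phi|_2\lesssim R^{\frac12}\|\nabla\phi\|_2 .
\end{equation}
We call a smooth function $\phi$ on $\R^3$ \emph{admissible} if $\phi\in L^2$ and $\nabla\phi\in L^2\cap L^{6/5}$. Then $\|\phi\|_2\lesssim\|\nabla\phi\|_{6/5}$. Since the moments of $G$ are in $L^2+L^6$, such functions may be used as test functions below.

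\begin{lemma}\label{ext}
Let $\phi$ be an admissible vector field with $\dv\phi=0$ in $O_R$. There is a divergence free field $\cE\phi\in H^1_0(O_{2R})$, equal to $\phi$ in $O_R$, such that $\|\nabla\cE\phi\|_q\lesssim\|\nabla\phi\|_q$ for $q=\frac65$ and $q=2$.
\end{lemma}

\begin{proof}
The function $\dv(\chi_R\phi)$ is supported in the shell $R\le|x|\le2R$ and has zero mean. Bogovskii's operator of the shell \cite[Sect.~III.3]{Ga} is a right inverse of the divergence with values in $W^{1,q}_0$, and its norm is scale invariant. We subtract from $\chi_R\phi$ the image of $\dv(\chi_R\phi)$ under this operator, and use Hardy's inequality.
\end{proof}

Let $\Pi$ be the Fourier multiplier $\chi(|k|)$.

\begin{proposition}\label{macro}
We have
\begin{gather}
\|(1-\Pi)(u,\theta)\|_2+\|\nabla\Pi(u,\theta)\|_2\lesssim E,\label{korn}\\
\nls{a_G}+\ell^{-\frac12}|z|_2\lesssim E\lesssim D+\nin g+|r|_{\gamma_+}.\label{L6}
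\end{gather}
\end{proposition}

\begin{proof}
For a polynomial $\psi(v)$, the extension of $G$ by zero satisfies in $\R^3$
\begin{equation}\label{moment}
\dv\int v\psi G\dd v=\int\psi\,(g-\lambda G-\cL_UG)\dd v+\Big(\int(v\cdot n)\psi G\dd v\Big)\mathrm dS .
\end{equation}

\step1 Velocity and temperature. We take $\psi=\xi_i\xi_j-\frac13|\xi|^2\delta_{ij}$ and $\psi=\xi_i(|\xi|^2-5)$. In both cases $\int\psi M\dd v=0$ and $\int\xi\psi M\dd v=0$. So $G$ may be replaced by $G'$ in the surface term. By \eqref{Gprime} and \eqref{trace}, the right side of \eqref{moment} is $O(E)$ in $H^{-1}(\R^3)$. So is the contribution of $G^\perp$ to the left side. The contribution of $\P G$ is, respectively,
\[
(\mathbb Du)_{ij}:=\partial_iu_j+\partial_ju_i-\tfrac23\delta_{ij}\dv u\qquad\text{and}\qquad5\,\partial_i\theta .
\]
For $k\ne0$ we have $|\widehat{\mathbb Du}|^2=2|k|^2|\hat u|^2+\frac23|k\cdot\hat u|^2$. Hence $\min(1,|k|)(\hat u,\hat\theta)$ is $O(E)$ in $L^2(\R^3\setminus\{0\})$. Thus $(u,\theta)$ differs by a polynomial from an element of $L^2+\dot H^1$ of norm $O(E)$. The polynomial vanishes, because $(u,\theta)\in L^2+L^6$. This proves \eqref{korn}, and $\nls{(u,\theta)}\lesssim E$.

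\step2 Pressure. With $\tau=\int\xi\otimes\xi\,G^\perp\dd v$, the choice $\psi=\xi$ gives
\begin{equation}\label{mom}
\nabla p+(U\cdot\nabla)u+\dv\tau=\int\xi g\dd v-\lambda u\qquad\text{in }\Omega .
\end{equation}
The right side and $\tau$ are $O(E)$ in $L^2$. Let $f\in C_c^\infty(\Omega)$ and $\phi=\nabla\Delta^{-1}f$. The field $\phi-\cE\phi$ vanishes in $O_R$ and has divergence $f$. By the Calder\'on--Zygmund inequality its gradient is $O(\|f\|_q)$ in $L^q$ for $q=\frac65,2$, and so it is $O(\|f\|_{6/5})$ in $L^2$. Testing \eqref{mom} with it we find
\[
\Big|\int pf\dd x\Big|\lesssim E\,(\|f\|_2+\|f\|_{6/5}).
\]
By duality $\nls p\lesssim E$. Since $\rho=p-\theta$, we obtain
\begin{equation}\label{loc}
\nls{a_G}\lesssim E,\qquad \|a_G\|_{L^2(O_{2\ell})}\lesssim\ell E .
\end{equation}

\step3 Mass flux. We integrate $v\cdot\nabla\big[\chi_\ell\,(v\cdot n)\jv^{-2}G^2M^{-1}\big]$ over $\Omega\times\R^3$. Since $v\cdot\nabla(v\cdot n)\ge0$, and $\|\jv^{-1}v\cdot\nabla G\|\lesssim E$ by the equation, \eqref{loc} gives
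\[
|z|_2^2\lesssim\int_S\int(v\cdot n)^2\jv^{-2}G^2M^{-1}\dd v\dd S\lesssim\ell^{-1}(\ell E)^2+(\ell E)E\lesssim\ell E^2 .
\]
In particular $|U||z|_2\lesssim\delta E$, and this term can be absorbed in the definition of $E$.
\end{proof}

\section{Balance laws and the $L^4$ estimate}\label{sec:L4}

\subsection{Estimate of $\|a_G\|_4$}

\begin{proposition}\label{drift}
Let $\lambda=0$, let $g$ be microscopic, and put $E'=E+\ell^{1/2}|j|_2$. Then $\|p\|_2\lesssim E'$. If $U\ne0$, then
\begin{equation}\label{L4}
\|a_G\|_4\lesssim(E'\|G\|_w)^{\frac12}+|U|^{-\frac14}E' .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathfrak s=\frac32\theta-\rho$ and $q=\frac12\int\xi(|\xi|^2-5)G^\perp\dd v$. Then $\rho=\frac15(3p-2\mathfrak s)$ and $\theta=\frac25(p+\mathfrak s)$. Besides \eqref{mom}, whose right side now vanishes, \eqref{moment} and \eqref{flux} give
\[
\dv(u+U\rho)=j\dd S\quad\text{in }\R^3,\qquad\qquad\dv(q+U\mathfrak s)=0\quad\text{in }\Omega .
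\]

\step1 Weak forms in $\R^3$. Let $\varphi$ be an admissible scalar function. We test the last equation with $(1-\chi_R)\varphi$. By \eqref{loc}, $|U|\,\|a_G\|_{L^2(O_{2R})}\lesssim\delta E$. Hence, by Hardy's inequality,
\begin{equation}\label{w1}
\int\mathfrak s\,U\cdot\nabla\varphi=O(E\|\nabla\varphi\|_2).
\end{equation}
The mass equation, \eqref{trace} and \eqref{w1} give
\begin{equation}\label{w2}
\int u\cdot\nabla\varphi=-\frac35\int p\,U\cdot\nabla\varphi+O(E'\|\nabla\varphi\|_2).
\end{equation}
If $\phi$ is an admissible field with $\dv\phi=0$ in $O_R$, we test \eqref{mom} with $\phi-\cE\phi$ and get in the same way
\begin{equation}\label{w3}
\int p\dv\phi+\int u\cdot(U\cdot\nabla)\phi=O(E\|\nabla\phi\|_2).
\end{equation}

\step2 Pressure. For $f\in C_c^\infty(\Omega)$ we use \eqref{w3} with $\phi=\nabla\Delta^{-1}f$, and \eqref{w2} with $\varphi=U\cdot\phi$. It follows that
\[
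\big\|p-\tfrac35\mathbf 1_\Omega(U\cdot\nabla)^2\Delta^{-1}p\big\|_2\lesssim E' .
\]
The operator $\mathbf 1_\Omega(U\cdot\nabla)^2\Delta^{-1}$ has norm $O(|U|^2)$ both on $L^2$ and on $L^2+L^6$. A Neumann series gives $\|p\|_2\lesssim E'$.

\step3 Derivative along the stream. By \eqref{w1} and Step 2, $U\cdot\nabla\theta=O(E')$ in $\dot H^{-1}$. Write a field in $C_c^\infty(\R^3)$ as $\phi+\nabla\varphi$ with $\dv\phi=0$. We apply \eqref{w3} to $\phi$ and \eqref{w2} to $U\cdot\nabla\varphi$, and find $(U\cdot\nabla)u=O(E')$ in $\dot H^{-1}$. Together with \eqref{korn}, this shows that $b=\Pi(u,\theta)$ satisfies
\[
\int\Big(|k|^2+\frac{|U\cdot k|^2}{|k|^2}\Big)|\hat b|^2\dd k\lesssim E'^2 .
\]
Take $U$ along the first axis and write $k=(k_1,k')$. By Young's inequality the symbol above is at least $|U\cdot k|^{1/2}|k|\ge|U|^{1/2}|k_1|^{1/2}|k'|$. The embeddings $\dot H^{1/4}(\R)\subset L^4$ and $\dot H^{1/2}(\R^2)\subset L^4$, with Minkowski's inequality, give $\|b\|_4\lesssim|U|^{-1/4}E'$.

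Finally $a_G\lesssim a_1+|b|$ with $\|a_1\|_2\lesssim E'$, and also $a_G\lesssim\|G\|_w$. So $a_G\lesssim\min(a_1,\|G\|_w)+|b|$, which gives \eqref{L4}.
\end{proof}

\subsection{Proof of Theorem \ref{thmlin}}\label{sub:lin}

\step1 A priori bounds for $\lambda>0$. By \eqref{L6}, $|z|_2|j|_2\lesssim\ell^{1/2}|j|_2E$ and $|U||z|_2^2\lesssim\delta E^2$. Also
\[
|\langle g,G\rangle_U|\lesssim(\nin g+\|a_{\P g}\|_{6/5})E\qquad\text{and}\qquad|\langle g,G\rangle_U|\lesssim\lambda^{-\frac12}\nin gD .
\]
For small $\delta$, \eqref{en} and \eqref{L6} therefore give
\begin{equation}\label{apriori}
E\lesssim\cN(g,r)+\|a_{\P g}\|_{6/5}\qquad\text{and}\qquad E\lesssim\lambda^{-\frac12}\cN(g,r).
\end{equation}

\step2 Existence. If $K$ is omitted, \eqref{pen} is solved explicitly, because a ray meets the sphere at most once. One first solves with zero inflow, obtaining $G_1$, and then adds the solution with no source and inflow $z(G_1)\mu+r$. By the energy identities of these two problems and the formula along rays, the result has finite norms $\|\cdot\|_\nu$ and $\|\cdot\|_w$. For $r=0$ it satisfies $\|G\|\lesssim\lambda^{-1}\|g\|$ and $\|G\|_w\lesssim\lambda^{-1}\|g\|_w$.

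The operator $K$ is bounded in both these norms. So \eqref{pen} is solvable by a Neumann series when $\lambda$ equals a large absolute constant $\lambda_0$. The second bound in \eqref{apriori} and Proposition \ref{Linf} control $\|G\|_\nu+\|G\|_w$, locally uniformly in $\lambda\in(0,\lambda_0]$. The method of continuity then gives solvability for all such $\lambda$.

The first bound in \eqref{apriori}, \eqref{L6} and Proposition \ref{Linf} are uniform in $\lambda$. As $\lambda\to0$, a subsequence of the solutions and of their traces converges weakly-$*$. The limit is a solution of \eqref{lin} in $\cX$ which satisfies \eqref{lin1}. Then \eqref{lin2} follows from Propositions \ref{Linf} and \ref{drift}, because $\sigma\le R^{1/2}\le\ell^{1/2}$ and $\sigma\ell^{1/2}=R$.

\step3 Uniqueness. Let $G\in\cX$ solve \eqref{lin} with zero data. By Proposition \ref{drift}, $p\in L^2$. A direct computation gives
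\[
\Big|\int v\,G^2M^{-1}\dd v-U\int G^2M^{-1}\dd v\Big|\lesssim(|p|+a_{G^\perp})\,a_G .
\]
If $U=0$, then \eqref{noflux} holds with $\phi_t=\chi_t$, since $a_G\in L^6$ and $\|\nabla\chi_t\|_3\lesssim1$. If $U\ne0$ is along the first axis, we take $\phi_t=\chi(|x_1|/t^2)\chi(|x'|/t)$. Then $\|\partial_1\phi_t\|_2+\|\nabla\phi_t\|_4\lesssim1$, the support of $\nabla\phi_t$ recedes to infinity, and $a_G\in L^4$. So \eqref{noflux} holds again. Now \eqref{en} and \eqref{L6} give $E^2\lesssim\delta E^2$, whence $G=0$.\qed

\section{The linearized flows in a gas at rest}\label{sec:rest}

Until Proposition \ref{trunc}, the norms are those with $U=0$. For $e,W\in\R^3$ we let $A_e,B_W\in\cX$ solve
\[
\cT_0A_e=\cT_0B_W=0,\qquad \cB A_e=\cB(\mu\,v\cdot e),\qquad \cB B_W=\mu\,v\cdot V\quad\text{on }\gamma_+ .
\]
These are the flows produced by a translation and by a rotation of the sphere. By uniqueness they are linear in $e$ and $W$, and covariant under rotations. Under the \emph{inversion} $(x,v)\mapsto(-x,-v)$, $A_e$ is odd and $B_W$ is even. In Subsections \ref{sub:stokes} and \ref{sub:far} we take $|e|=|W|=1$.

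\subsection{Approximation by Stokes flows}\label{sub:stokes}

We define the microscopic functions
\[
\Xi=\cL_0^{-1}\big[\mu(v\otimes v-\tfrac13|v|^2I)\big],\qquad\Theta=\cL_0^{-1}\big[\tfrac12\mu\,v(|v|^2-5)\big].
\]
The first is even in $v$ and the second is odd. By isotropy there are $\eta,\kappa>0$, the viscosity and the conductivity, such that
\[
\int v_kv_l\,\Xi_{ij}\dd v=\eta\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\frac12\int v_k(|v|^2-3)\Theta_i\dd v=\kappa\,\delta_{ik}.
\]
Both functions have finite norm $\|\cdot\|_w$. Indeed, let $f$ be one of them divided by $\mu^{1/2}$. Then $f$ is bounded, because $\mathbf k(v,\cdot)$ is bounded in $L^2$. With $w_t=\min(w,t)$, Lemma \ref{coll}(ii) gives $|w_tf|\lesssim\jv^{-2}\sup|w_tf|+1$. This bounds $w_tf$ uniformly in $t$.

With $y=|x|/R$, the classical solutions of $-\eta\Delta u+\nabla p=0$, $\dv u=0$ with boundary values $e$ and $V$ are
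\begin{equation}\label{stokes}
\begin{gathered}
u_e=\alpha(y)\,e+\beta(y)(e\cdot n)n,\qquad\alpha=\frac3{4y}+\frac1{4y^3},\qquad\beta=\frac3{4y}-\frac3{4y^3},\qquad p_e=\frac{3\eta\,e\cdot n}{2Ry^2},\\
u^W=y^{-2}\,W\times n,\qquad p^W=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{approx}
For $R\ge1$ we have
\[
A_e=\mu(v\cdot u_e+p_e)-\Xi:\nabla u_e+A'_e,\qquad B_W=\mu\,v\cdot u^W-\Xi:\nabla u^W+B'_W,
\]
where $G=A'_e$ and $G=B'_W$ satisfy
\begin{equation}\label{rem}
\|G^\perp\|_\nu+\nls{a_G}+\|p\|_2+|\cB G|_{\gamma_-}+\|G\|_w\lesssim1 .
\end{equation}
For all $R>0$, $G=A_e$ and $G=B_W$ satisfy
\begin{equation}\label{AB}
\|G^\perp\|_\nu+\nls{a_G}+\|p\|_2\lesssim\sigma,\qquad\|G\|_w\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $(u,p)$ be either of the Stokes solutions. The remainder solves \eqref{lin} with
\[
g=v\cdot\nabla(\Xi:\nabla u)-\mu\,v\cdot\nabla p,\qquad r=\cB(\Xi:\nabla u).
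\]
The source is odd in $v$, and $\int vg\dd v=\eta\Delta u-\nabla p=0$. So it is microscopic. By \eqref{flux}, $j(r)=0$. By scaling,
\[
\nin g\lesssim R^{-\frac12},\qquad|r|_{\gamma_+}\lesssim1,\qquad\|\jv^{-1}g\|_w+|r|_w\lesssim R^{-1}.
\]
Thus $\cN(g,r)\lesssim1$ and $\cD(g,r)\lesssim R^{-1/2}$, and \eqref{rem} follows from Theorem \ref{thmlin}. For $R\ge1$, \eqref{AB} follows from \eqref{rem} and \eqref{stokes}. For $R\le1$ we apply Theorem \ref{thmlin} directly, with $\cN\lesssim R$ and $\cD\lesssim1$.
\end{proof}

\subsection{Far field}\label{sub:far}

As in \cite{Ma,EGM}, we cut off near the obstacle and take the Fourier transform of the balance laws. We use the convention $\hat f=\int f\E^{-ik\cdot x}\dd x$. Let $\zeta=1-\chi_\ell$.

\begin{lemma}\label{far}
Let $G\in\cX$ and let $g=\cT_0G$ be microscopic. Assume that
\[
\|G^\perp\|_\nu+\nls{a_G}+\|p\|_2+\nin g+\ell^{-\frac32}\|a_{g/\jv}\|_1\le N,\qquad\int q\cdot\nabla\zeta\dd x=0 .
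\]
Put $\mathbf f=\int(pI+\tau)\nabla\zeta\dd x$ and $\cU=(8\pi\eta)^{-1}\curl(\mathbf f\times n)$. Then
\[
|\mathbf f|\lesssim\ell^{\frac12}N,\qquad\|G-\mu\,v\cdot\cU\|_\nu\lesssim\ell N .
\]
\end{lemma}

\begin{proof}
In the whole space, $\cT_0(\zeta G)=\zeta g+(v\cdot\nabla\zeta)G$, and $\|a_G\|_{L^2(O_{2\ell})}\lesssim\ell N$. We test this equation in $v$ with $\Xi/\mu$ and $\Theta/\mu$, and obtain
\begin{equation}\label{const}
\zeta\tau+\eta\,\mathbb D(\zeta u)=b-\dv m,\qquad\zeta q+\kappa\nabla(\zeta\theta)=b'-\dv m' .
\end{equation}
Here $m,m'$ are moments of $\zeta G^\perp$, and $b,b'$ are moments of the source. They satisfy
\[
\|(m,m',b,b')\|_2\lesssim N,\qquad\|(b,b')\|_1\lesssim\ell^{\frac32}N .
\]
The conservation laws are
\[
\dv(\zeta u)=u\cdot\nabla\zeta,\qquad\dv\big(\zeta(pI+\tau)\big)=(pI+\tau)\nabla\zeta,\qquad\dv(\zeta q)=q\cdot\nabla\zeta .
\]
Their right sides are supported in $\overline{O_{2\ell}}$. The first is $O(\ell^{3/2}N)$ in $L^1$, and the other two are $O(\ell^{1/2}N)$ in $L^1$. In particular $|\mathbf f|\lesssim\ell^{1/2}N$. Their Fourier transforms are, in order,
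\[
O(\ell^{\frac32}N),\qquad\mathbf f+O(\ell^{\frac32}N|k|),\qquad O(\ell^{\frac32}N|k|).
\]
We insert \eqref{const} and project the momentum equation on $k^\perp$. The component of $\widehat{\zeta u}$ along $k$ is given by the mass equation. The Stokeslet $\cU$ has transform $\eta^{-1}|k|^{-2}(I-|k|^{-2}k\otimes k)\mathbf f$. We thus find, for $k\neq0$,
\[
|\widehat{\zeta u}-\hat\cU|+|\widehat{\zeta\theta}|\lesssim\ell^{\frac32}N|k|^{-1}+|\hat m|+|\hat m'| .
\]
The right side is $O(\ell N)$ in $L^2(|k|\le1/\ell)$. On $|k|\ge1/\ell$, the functions $\widehat{\zeta u}$ and $\widehat{\zeta\theta}$ are $O(\ell N)$ in $L^2$ directly by \eqref{const}, and so is $\hat\cU$. As in Section \ref{sec:L6}, there is no contribution from $k=0$. Hence $\|\zeta u-\cU\|_2+\|\zeta\theta\|_2\lesssim\ell N$. Since $\rho=p-\theta$ and $\|\chi_\ell G\|_\nu\lesssim\ell N$, the proof is complete.
\end{proof}

For $A_e$, $B_W$ and $B'_W$, the number $\int q\cdot\nabla\zeta$ is a rotation invariant linear function of $e$ or $W$. So it vanishes. For $B_W$ and $B_W'$, the inversion gives $\mathbf f=0$. The source of $B'_W$ is $O(R^{-2}y^{-4})$, hence $O(R)$ in $L^1$. Lemmas \ref{approx} and \ref{far} give
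\begin{equation}\label{L2}
\|A_e-\mu\,v\cdot\cU\|_\nu+\|B_W\|_\nu\lesssim\ell\sigma\ \text{ with }|\mathbf f|\lesssim R,\qquad\qquad\|B'_W\|_\nu\lesssim R\ \text{ if }R\ge1 .
\end{equation}

\subsection{Truncation and change of Maxwellian}

Let $\|G\|_*$ be the norm of $\E^{\jv}G$ in $L^2(\mu^{-1}\mathrm dv\,\mathrm dx)$. If $\cT_0G=g$ and $\|G\|_\nu+\|G\|_w<\infty$, then
\begin{equation}\label{weight}
\|G\|_*\lesssim\|G\|+\|g\|_*+R\|G\|_w .
\end{equation}
To see this, multiply the equation by $m^2G/\mu$, with $m=\exp\min(\jv,t)$. We have $m(v)/m(v')\le\E^{|v-v'|}$. By Lemma \ref{coll}(ii) and Schur's test, the term with $K$ is at most
\[
C\nin{mG}^2\le\tfrac12\|\nu^{1/2}mG\|^2+C'\|G\|^2 .
\]
The boundary term is $O(R^2\|G\|_w^2)$. Then let $t\to\infty$.

\begin{proposition}\label{trunc}
Let $U\ne0$ and let $\delta$ be small. We can write $A_e=\tilde A_e+\mu\,v\cdot\tilde u_e$, linearly in $e$, where $\tilde u_e(x)$ is divergence free and vanishes near $S$, and
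\begin{equation}\label{t1}
|\tilde u_e|\lesssim\delta|e|,\qquad\|\tilde A_e\|_w\lesssim|e|,\qquad\|\tilde A_e\|_*\lesssim\ell\sigma\delta^{-\frac12}|e|,\qquad\|B_W\|_*\lesssim\ell\sigma|W| .
\end{equation}
The functions $\cT_U\tilde A_e$ and $\cT_UB_W$ are microscopic. In the norms attached to $M=\mu_U$,
\begin{gather}
\tn{\tilde A_e}\lesssim|e|,\qquad\tn{B_W}\lesssim|W|,\qquad\cD(\cT_U\tilde A_e,0)\lesssim\delta^{\frac12}|e|,\qquad\cD(\cT_UB_W,0)\lesssim\delta|W|,\label{t2}\\
\nin{Q(X,B_W)}\lesssim\ell|W|\min\big(\nls{a_X},\ \sigma\|X\|_w\big)\quad\text{for every }X.\label{t3}
\end{gather}
The same holds, with the same $\tilde A_e$, if $U$ is replaced by $-U$. Inequality \eqref{t3} also holds for $U=0$.
\end{proposition}

\begin{proof}
Take $|e|=|W|=1$, and with $\mathbf f$ as in \eqref{L2} let
\[
\tilde u_e=(8\pi\eta)^{-1}\curl\big[(1-\chi_{1/|U|})\,\mathbf f\times n\big].
\]
It vanishes for $|x|\le1/|U|$, equals $\cU$ for $|x|\ge2/|U|$, and satisfies $|\tilde u_e|+|x||\nabla\tilde u_e|\lesssim R/|x|$. Therefore
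\[
|\tilde u_e|+|\nabla\tilde u_e|\lesssim\delta,\qquad\|\tilde u_e\|_6+\|\nabla\tilde u_e\|_2\lesssim R|U|^{\frac12}=\sigma\delta^{\frac12},\qquad\|\cU-\tilde u_e\|_2\lesssim R|U|^{-\frac12}=\ell\sigma\delta^{-\frac12}.
\]
The function $\cT_0\tilde A_e=-\mu\,v\otimes v:\nabla\tilde u_e$ is microscopic. Now \eqref{t1} follows from \eqref{AB}, \eqref{L2} and \eqref{weight}.

To change the Maxwellian we use
\begin{equation}\label{ratio}
\big|\sqrt{\mu/M}-1\big|+\big|\sqrt{M/\mu}-1\big|\lesssim|U|\E^{\jv/2}.
\end{equation}
If $\pi(v)$ is a collision invariant, then $M\pi$ is in the null space of $\cL_U$, and $\mu\pi-M\pi=O(|U|)$. Hence the quantities $\|G^\perp\|_\nu$ and $\nls{a_G}$ attached to $M$ are bounded by those attached to $\mu$, plus $|U|\|G\|_*$, up to a constant. For $G=\tilde A_e$ and $G=B_W$ this last term is $O(\sigma\delta^{1/2})$. Moreover
\[
\|a_G\|_4\lesssim(\|G\|_*\|G\|_w)^{\frac12}\lesssim R^{\frac12}|U|^{-\frac14}.
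\]
This proves the first two bounds in \eqref{t2}. The other two follow from $\cT_UG=\cT_0G-2Q(M-\mu,G)$, $\|M-\mu\|_w\lesssim|U|$ and Lemma \ref{coll}(iii).

Finally $a_{B_W}\lesssim1$ and $\|a_{B_W}\|_2\lesssim\ell\sigma\le\ell^{3/2}$. So $\|a_{B_W}\|_3\lesssim\ell$, and \eqref{t3} follows from H\"older's inequality.
\end{proof}

\section{Construction of the nonnegative solution}\label{sec:nonlin}

From now on the hypotheses of Theorem \ref{thm} are in force, and $B=B_W$. Lemma \ref{coll}(iii) and \eqref{norm} give
\begin{equation}\label{bil}
\cD(Q(G,H),0)\lesssim\delta^{\frac12}|U|^{-1}\tn G\,\tn H,\qquad\cD(0,r)\lesssim\ell R^{-1}|r|_{\gamma_+}+\ell^{-\frac12}|r|_w .
\end{equation}
Only the last two terms of \eqref{norm} are used in the first bound, and they are monotone in $|G|$.

\subsection{Iteration}

The function $F=M+G$ solves \eqref{main} if and only if $\cT_UG=Q(G,G)$ and
\[
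\cB G=r(G):=-\cB M+z(M+G)(\mu_V-\mu)\quad\text{on }\gamma_+ .
\]
Following \cite{AN,EGM}, we first replace $G$ in the quadratic term by $\bar G=\max(G,-M)$. Note that $|\bar G|\le|G|$ and $|\bar G_1-\bar G_2|\le|G_1-G_2|$. Let $\Phi(G)$ be the solution of \eqref{lin} with data $(Q(\bar G,\bar G),r(G))$. By \eqref{t2} we can fix $C_0$ so that $\tn{B-\tilde A_U}\le\frac12C_0|U|$.

\begin{proposition}\label{fixed}
For small $\delta_0$, $\Phi$ has a fixed point $G$ with $\tn G\le C_0|U|$, and
\begin{equation}\label{first}
\tn{G+\tilde A_U-B}\lesssim\delta^{\frac12}|U| .
\end{equation}
Problem \eqref{main} has at most one solution with $\tn{F-M}\le C_0|U|$.
\end{proposition}

\begin{proof}
Let $\tn G\le C_0|U|$. The function $\Phi(G)+\tilde A_U-B$ solves \eqref{lin} with the microscopic source $Q(\bar G,\bar G)+\cT_U\tilde A_U-\cT_UB$ and with
\[
r=-\cB(M-\mu-\mu\,v\cdot U)+(\mu_V-\mu-\mu\,v\cdot V)+z(M-\mu+G)(\mu_V-\mu).
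\]
Here $|r|_{\gamma_+}\lesssim R|U|^2$ and $|r|_w\lesssim\ell^{1/2}|U|^2$. By \eqref{lin2}, \eqref{t2} and \eqref{bil}, $\tn{\Phi(G)+\tilde A_U-B}\lesssim\delta^{1/2}|U|$. So $\Phi$ preserves the ball. For $G_1,G_2$ in the ball, \eqref{bil} gives
\begin{equation}\label{contr}
\cD\big(Q(\bar G_1+\bar G_2,\bar G_1-\bar G_2),\ z(G_1-G_2)(\mu_V-\mu)\big)\lesssim\delta^{\frac12}\tn{G_1-G_2}.
\end{equation}
Hence the iterates of $\Phi$ converge to a fixed point. Inequality \eqref{contr} also holds without the bars, and this gives uniqueness.
\end{proof}

\subsection{Positivity}

\begin{proposition}\label{pos}
For the fixed point $G$, the function $F=M+G$ is nonnegative. Hence $\bar G=G$, and $F$ solves \eqref{main}.
\end{proposition}

\begin{proof}
Write $F=F^+-F^-$, so that $\bar G=G+F^-$. The equation for $G$ reads $v\cdot\nabla F=Q(F^+,F^+)+\cL_UF^-$. Where $F<0$ the loss term vanishes. Therefore
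\begin{equation}\label{neg}
v\cdot\nabla F^-=-\mathbf 1_{F<0}\big[Q^+(F^+,F^+)+\cL_UF^-\big].
\end{equation}
Since $z(F)=1+O(\ell^{1/2}|U|)>0$, we have $F^-=0$ on $\gamma_+$. Moreover
\[
F^-\le|G^\perp|+(|\P G|-M)_+\le|G^\perp|+|\P G|^2/M,
\]
and $a_G\in L^4$. So $\|F^-\|_\nu<\infty$. We multiply \eqref{neg} by $F^-/M$ and integrate, obtaining $\frac12|F^-|_{\gamma_-}^2+\langle\cL_UF^-,F^-\rangle_U\le0$. Thus $\cL_UF^-=0$, and by \eqref{neg} $F^-$ is nonincreasing along rays. Almost every ray either starts on $\gamma_+$, where $F^-=0$, or comes from infinity, and then $F^-$ is square integrable along it. In both cases $F^-=0$.
\end{proof}

\subsection{Dependence on the radius}

\begin{lemma}\label{cont}
For fixed $U$ and $W$, the force $\cF(F)$ is a continuous function of $R$.
\end{lemma}

\begin{proof}
Let $G$ be the solution for the radius $R$. Let $G_1$ be the solution for the radius $tR$, $\frac12\le t\le2$, composed with $x\mapsto tx$. Then $\tn{G_1}\lesssim|U|$, $\cB G_1=r(G_1)$, and
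\[
\cT_UG_1=Q(G_1,G_1)+(t-1)\big[Q(G_1,G_1)-\cL_UG_1\big].
\]
The bracket is microscopic, and its norm $\cD(\cdot,0)$ is $O(|U|)$. By \eqref{lin2} and \eqref{contr} without the bars, $\tn{G_1-G}\lesssim|t-1||U|$. In particular the traces are continuous in $t$.
\end{proof}

\section{Estimate of the lift}\label{sec:lift}

\subsection{A reciprocity identity}

We write $H^\sharp(x,v)=H(x,-v)$, and $\Psi_e=A_e-\mu\,v\cdot e$ on $\gamma$. For microscopic $g$ we define
\[
\cJ(g,r)=-\langle g,A_e^\sharp\rangle_0-\int_{\gamma_+}r\,\Psi_e^\sharp\,\mu^{-1}\dd\gamma,\qquad
\cJ_U(g,r)=-\langle g,\tilde A_e^\sharp\rangle_U-\int_{\gamma_+}r\,\Psi_e^\sharp\,\mu^{-1}\dd\gamma .
\]
The integration in $v$ is done first, so only the microscopic part of the second factor contributes.

\begin{lemma}\label{recip}
Let $|e|=1$. Let $Y$ solve \eqref{lin} with $g$ microscopic and $\cD(g,r)+\tn Y<\infty$. Then
\[
|\cF(Y)\cdot e-\cJ_U(g,r)|\lesssim\sigma^2\delta^{\frac12}\tn Y,\qquad|\cJ_U(g,r)|\lesssim\sigma\nin g+R|r|_{\gamma_+}.
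\]
\end{lemma}

\begin{proof}
The map $\sharp$ commutes with $Q$ and exchanges $\mu_U$ and $\mu_{-U}$. So the second bound follows from \eqref{t2} for $-U$, and from $|\Psi_e|_w\lesssim1$.

Let $\tilde g=\cT_{-U}\tilde A_e$. Then $(-v\cdot\nabla+\cL_U)\tilde A_e^\sharp=\tilde g^\sharp$, and Green's formula gives
\[
\langle g,\tilde A_e^\sharp\rangle_U-\langle Y,\tilde g^\sharp\rangle_U=-\int_S\int(v\cdot n)\,YA_e^\sharp M^{-1}\dd v\dd S .
\]
There is no flux at infinity, since $a_Y\in L^6$, $\|\tilde A_e\|_*<\infty$ and $\|\nabla\chi_t\|_3\lesssim1$. As $\tilde g$ is microscopic, \eqref{t2} gives
\[
|\langle Y,\tilde g^\sharp\rangle_U|\lesssim\|Y^\perp\|_\nu\,\sigma\delta^{\frac12}\lesssim\sigma^2\delta^{\frac12}\tn Y .
\]
By \eqref{ratio}, replacing $M$ with $\mu$ in the surface integral costs $O(|U|\,|Y|_\gamma R)=O(\sigma^2\delta\tn Y)$.

After this replacement we insert $A_e^\sharp=-\mu\,v\cdot e+\Psi_e^\sharp$. The first term contributes $-\cF(Y)\cdot e$. In the second we write $Y=z(Y)\mu+\cB Y$. Since $\cB\Psi_e=0$ on $\gamma_+$, \eqref{flux} shows that $\Psi_e$ has no mass flux. So $z(Y)\mu$ does not contribute. On $\gamma_-$ we have $\Psi_e^\sharp=z(\Psi_e)\mu$, while $\cB Y$ has no flux through $\gamma_-$. What remains is $-\int_{\gamma_+}r\Psi_e^\sharp\mu^{-1}\dd\gamma$, and the lemma follows.
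\end{proof}

\subsection{The lift coefficient}

Let $X_U=\mu\,v\cdot U-A_U$. This is the linearized flow past the sphere at rest, and $\|X_U\|_w\lesssim|U|$. We define
\begin{equation}\label{defH}
\cH(U,W,e)=\cJ\big(2Q(X_U,B_W),\ z(X_U)\,\mu\,v\cdot V\big).
\end{equation}
By \eqref{AB} and \eqref{t3} this is a well defined trilinear form on $\R^3$. It is invariant under rotations, and so it is a multiple of the determinant. We define $h(R)$ by
\begin{equation}\label{defh}
\cH(U,W,e)=\pi R^2h(R)\,(U\times W)\cdot e .
\end{equation}

\begin{proposition}\label{liftprop}
Inequality \eqref{lift} holds.
\end{proposition}

\begin{proof}
Let $G_0$ be the solution for $W=0$, and let $Y=G-G_0-B$. By uniqueness, $G_0$ is invariant under the rotations about $U$. So $\cF(G_0)\cdot e=0$. By the inversion, $\cF(B)=0$. Clearly $\cF(M)=0$. Thus $\cF(F)\cdot e=\cF(Y)\cdot e$.

\step1 Size of $Y$. The function $Y$ solves \eqref{lin} with
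\begin{align*}
g&=2Q(M-\mu+G_0,B)+Q(B,B)+Q(G+G_0+B,Y),\\
r&=(\mu_V-\mu-\mu\,v\cdot V)+z(M-\mu+G)(\mu_V-\mu).
\end{align*}
By \eqref{t3} and \eqref{bil}, $\cD(g,r)\lesssim\ell|U||W|+\delta^{1/2}\tn Y$. Hence
\begin{equation}\label{Y}
\tn Y\lesssim\delta|W| .
\end{equation}

\step2 Principal part of the data. Put
\begin{gather*}
g_2=2Q(X_U,B)+Q(B,B),\qquad r_2=z(X_U)\,\mu\,v\cdot V+r_W,\\
r_W=z(B)\,\mu\,v\cdot V+\tfrac12\mu\big((v\cdot V)^2-|V|^2\big).
\end{gather*}
We have
\[
M-\mu+G_0-X_U=(M-\mu-\mu\,v\cdot U)+\mu\,v\cdot\tilde u_U+(G_0+\tilde A_U).
\]
The first two terms are $O(\delta|U|)$ in $\|\cdot\|_w$. By \eqref{first}, the third is $O(\delta^{1/2}|U|)$ in $\tn\cdot$. So \eqref{t3}, \eqref{bil} and \eqref{Y} give
\[
\nin{g_2}\lesssim\sigma\delta|W|,\qquad\nin{g-g_2}\lesssim\sigma\delta^{\frac32}|W| .
\]
On $\gamma$, \eqref{first} gives $|M-\mu+G-X_U-B|_\gamma\lesssim R\delta^{1/2}|U|$. By Taylor's formula for $\mu_V$,
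\[
|r-r_2|_{\gamma_+}\lesssim R\delta^{\frac12}|U||W| .
\]
Since $\sigma^2\delta=R^2|U|$, Lemma \ref{recip} yields
\[
|\cF(F)\cdot e-\cJ_U(g_2,r_2)|\lesssim\sigma^2\delta^{\frac32}|W|=\delta^{\frac12}R^2|U||W| .
\]

\step3 Removal of the stream. As $g_2$ is microscopic, $\langle g_2,A_e^\sharp\rangle_0=\langle g_2,\tilde A_e^\sharp\rangle_0$. By \eqref{ratio} and \eqref{t1},
\[
|\cJ_U(g_2,r_2)-\cJ(g_2,r_2)|\lesssim|U|\,\nin{g_2}\|\tilde A_e\|_*\lesssim\sigma^2\delta^{\frac32}|W| .
\]
Finally, $Q(B,B)$ and $r_W$ are even under the inversion, while $A_e$ and $\Psi_e$ are odd. Hence $\cJ(Q(B,B),r_W)=0$, and $\cJ(g_2,r_2)=\cH(U,W,e)$.
\end{proof}

\section{The two limits of the lift coefficient}\label{sec:limits}

In this section all norms are taken with respect to $\mu$. The vectors $U,W,e$ are the arguments of the form $\cH$, and we choose them to be orthonormal with $e=U\times W$. Then $\cH=\pi R^2h(R)$.

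\subsection{The continuum limit}

\begin{proposition}\label{large}
For $R\ge1$, $\cH=\pi R^2+O(R^{3/2})$.
\end{proposition}

\begin{proof}
We begin with the boundary term. The datum $r=z(X_U)\mu\,v\cdot V$ has $|r|_{\gamma_+}\lesssim R$. It has no mass flux, because $V$ is tangential. Hence $\Psi_e$ may be replaced by $\cB\Psi_e=\cB A'_e-\cB(\Xi:\nabla u_e)$. By \eqref{rem}, $|\cB\Psi_e|_{\gamma_-}\lesssim1$. So the boundary term is $O(R)$.

Let $u_1=U-u_U$ and $u_2=u^W$. By Lemma \ref{approx}, \eqref{stokes} and \eqref{L2},
\[
\nls{a_{X_U-\mu v\cdot u_1}}\lesssim1,\qquad\|B_W-\mu\,v\cdot u_2\|_\nu\lesssim R,\qquad\|A_e^\perp+\Xi:\nabla u_e\|_\nu\lesssim1 .
\]
With $Q_0=Q(\mu\,v\cdot u_1,\mu\,v\cdot u_2)$, \eqref{t3} and Lemma \ref{coll}(iii) give
\[
\nin{Q(X_U,B_W)-Q_0}\lesssim R,\qquad\nin{Q_0}\lesssim R^{\frac32}.
\]
Since $\|A_e^\perp\|_\nu\lesssim R^{1/2}$ and $\Xi$ is even, we obtain
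\[
\cH=2\langle Q_0,\Xi:\nabla u_e\rangle_0+O(R^{\frac32}).
\]
For $c\in\R^3$, the function $\mu\E^{c\cdot v}$ is a Maxwellian. Differentiating $Q(\mu\E^{c\cdot v},\mu\E^{c\cdot v})=0$ twice at $c=0$, we find $2Q_0=\cL_0[\mu(v\cdot u_1)(v\cdot u_2)]$. Since $\dv u_e=0$,
\begin{equation}\label{RKint}
2\langle Q_0,\Xi:\nabla u_e\rangle_0=\iint\mu\,(v\cdot u_1)(v\cdot u_2)\,v\otimes v:\nabla u_e\dd v\dd x=\int_\Omega(u_1\otimes u_2+u_2\otimes u_1):\nabla u_e\dd x .
\end{equation}
The last integral equals $\pi R^2$, as shown in Appendix \ref{app}.
\end{proof}

\subsection{The free molecular limit}

\begin{proposition}\label{small}
For $R\le1$, $\cH=-\frac23\pi R^2+O(R^{5/2})$.
\end{proposition}

\begin{proof}
\step1 Splitting. Let $G$ be $A_U$, $A_e$ or $B_W$, and let $r$ be its boundary datum. Let $G^{\rm b}$ solve $(v\cdot\nabla+\nu)G^{\rm b}=0$, with $G^{\rm b}=r$ on $\gamma_+$ and $G^{\rm b}=0$ on the rays coming from infinity. It vanishes on $\gamma_-$, so $\cB G^{\rm b}=r$ on $\gamma_+$. Since $\nu\gtrsim|v|$,
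\[
|G^{\rm b}(x,v)|\lesssim\jv\,\mu\,\E^{-c|x|}\,\mathbf 1_{\mathcal C_x}(v).
\]
Here $\mathcal C_x$ is the cone of the velocities which reach $x$ from the sphere. It lies in $\{v\cdot x>0\}$, and its solid angle is $O(R^2/|x|^2)$. As $\mathbf k(\cdot,v')$ is bounded in $L^2$, with or without the weight $\jv^{1/2}$ after division by $\langle v'\rangle^{1/2}$, we get
\[
a_{G^{\rm b}}\lesssim\frac R{|x|}\E^{-c|x|},\qquad a_{KG^{\rm b}}\lesssim\frac{R^2}{|x|^2}\E^{-c|x|}.
\]
Thus $a_{G^{\rm b}}$ is $O(R)$ in $L^2\cap L^{6/5}$, and $a_{KG^{\rm b}}$ is $O(R^{3/2})$ in $L^2\cap L^{6/5}$. The function $G^{\rm s}=G-G^{\rm b}$ solves \eqref{lin} with data $(KG^{\rm b},0)$. By \eqref{lin1},
\begin{equation}\label{scat}
\|(G^{\rm s})^\perp\|_\nu+\nls{a_{G^{\rm s}}}+|G|_{\gamma_-}\lesssim R^{\frac32}.
\end{equation}

\step2 The volume term. We write
\[
\langle Q(X_U,B),A_e^\sharp\rangle_0=\langle Q(X_U,B),(A_e^{\rm s})^\sharp\rangle_0+\langle Q(X_U,B^{\rm s}),(A_e^{\rm b})^\sharp\rangle_0+\langle Q(X_U,B^{\rm b}),(A_e^{\rm b})^\sharp\rangle_0 .
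\]
The first term is $O(R^{5/2})$ by \eqref{t3} and \eqref{scat}. The second is bounded by $\int a_{B^{\rm s}}a_{A_e^{\rm b}}\dd x\lesssim R^{5/2}$.

In the third term, the loss term proportional to $B^{\rm b}(x,v)$ gives zero, because $\mathcal C_x$ and $-\mathcal C_x$ are disjoint. The other loss term is $O(\E^{-|v|^2/4}R/|x|)$. For the gain term we use the conservation of energy and Carleman's representation \cite[App.~C]{GPV}. For hard spheres it gives
\[
|Q^+(f,g)(v)|\lesssim\int\frac{|g(v')|}{|v-v'|}\dd v'\ \sup_{\mathfrak P}\int_{\mathfrak P}|f|,
\]
where the supremum is over the planes $\mathfrak P\subset\R^3$. Hence, by the Cauchy--Schwarz inequality,
\[
\E^{|v|^2/4}|Q^+(X_U,B^{\rm b})|\lesssim\int_{\mathcal C_x}\frac{\langle v'\rangle\E^{-|v'|^2/4}}{|v-v'|}\dd v'\lesssim\frac R{|x|}.
\]
We multiply by $|A_e^{\rm b}|^\sharp/\mu$ and integrate over $v\in-\mathcal C_x$. The third term is therefore bounded by
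\[
C\int_\Omega R^3|x|^{-3}\E^{-c|x|}\dd x\lesssim R^{\frac52}.
\]

\step3 The boundary term. By \eqref{scat}, up to errors $O(R^{3/2})$ in $L^2$,
\[
z(X_U)=z(\mu\,v\cdot U)=-\sqrt{\pi/2}\;U\cdot n,\qquad\Psi_e^\sharp=\mu\,v\cdot e\quad\text{on }\gamma_+ .
\]
Since $V\cdot n=0$, we have $\int_{v\cdot n>0}(v\cdot n)(v\cdot V)(v\cdot e)\mu\dd v=(2\pi)^{-1/2}V\cdot e$. Consequently
\[
\cH=\frac12\int_S(U\cdot n)\,(W\times n)\cdot e\dd S+O(R^{\frac52})=\frac{2\pi}3R^2\,(W\times U)\cdot e+O(R^{\frac52}),
\]
and $(W\times U)\cdot e=-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}

Existence, uniqueness and positivity are Propositions \ref{fixed} and \ref{pos}. Inequality \eqref{lift} is Proposition \ref{liftprop}, and \eqref{limits} follows from Propositions \ref{large} and \ref{small}. Take $U\perp W$ with $|U|=|W|\to0$. By \eqref{lift}, $h$ is a locally uniform limit of normalized lifts, which are continuous in $R$ by Lemma \ref{cont}. So $h$ is continuous.

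For the corollary, choose $R_-<R_+$ so that $h\le-\frac12$ on $(0,R_-]$ and $h\ge\frac12$ on $[R_+,\infty)$. If $\delta\le\delta_1$ and $\delta_1$ is small, \eqref{lift} gives the asserted signs. By Lemma \ref{cont}, $\cF(F)\cdot(U\times W)$ vanishes for some $R\in(R_-,R_+)$. The problem is invariant under the reflection in the plane $W^\perp$. By uniqueness, $\cF(F)\cdot W=0$. So the force is parallel to $U$ at that radius.\qed

\appendix
\section{The Rubinow--Keller integral}\label{app}

We compute the last integral in \eqref{RKint}. By scaling it equals $R^2$ times its value for $R=1$. From \eqref{stokes} and $u_2\cdot n=0$,
\[
(u_1\otimes u_2+u_2\otimes u_1):\nabla u_e=\Big(\alpha'+\frac\beta y\Big)(u_1\cdot n)(e\cdot u_2)+\frac{2\beta}y(e\cdot n)(u_1\cdot u_2).
\]
Here
\[
\alpha'+\frac\beta y=-\frac3{2y^4},\qquad u_1\cdot n=(1-\alpha-\beta)\,U\cdot n,\qquad u_1\cdot u_2=(1-\alpha)\,U\cdot u_2 .
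\]
For $e=U\times W$ with $U,W$ orthonormal, the angular integrals are
\[
\int_{\mathbb S^2}(U\cdot n)\,e\cdot(W\times n)\dd n=-\frac{4\pi}3,\qquad\int_{\mathbb S^2}(e\cdot n)\,U\cdot(W\times n)\dd n=\frac{4\pi}3 .
\]
The factor $y^{-2}$ in $u_2$ cancels the Jacobian. The integral is therefore
\[
\frac{4\pi}3\cdot\frac32\int_1^\infty\Big[\frac1{y^4}\Big(1-\frac3{2y}+\frac1{2y^3}\Big)+\Big(\frac1{y^2}-\frac1{y^4}\Big)\Big(1-\frac3{4y}-\frac1{4y^3}\Big)\Big]\dd y=2\pi\Big(\frac1{24}+\frac{11}{24}\Big)=\pi .
\]

\end{document}
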